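\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\bg}{\mathbf g}\newcommand{\bmm}{\mathbf m}
\newcommand{\bh}{\mathbf h}\newcommand{\bff}{\mathbf f}
\newcommand{\bp}{\mathbf p}\newcommand{\bW}{\mathbf W}
\newcommand{\bR}{\mathbf R}\newcommand{\bH}{\mathbf H}
\newcommand{\HH}{\mathcal H}\newcommand{\CC}{\mathcal C}
\newcommand{\OO}{\mathcal O}\newcommand{\NN}{\mathcal N}
\newcommand{\la}{\lambda}\newcommand{\La}{\Lambda}
\newcommand{\de}{\delta}\newcommand{\ve}{\varepsilon}
\newcommand{\ep}{\epsilon_0}\newcommand{\vs}{\varsigma}
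\newcommand{\pr}{\partial}\newcommand{\les}{\lesssim}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title[Rough Einstein metrics down to scaling]{Rough solutions of the Einstein
vacuum equations down to scaling, in five or more space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the initial value problem for the Einstein vacuum equations in $n+1$
dimensions, $n\ge5$. We prove that the time of existence of a smooth solution is
controlled by the local $H^s\times H^{s-1}$ norm of its data for every $s>n/2$.
This is the entire range above the scaling exponent. It gains a full derivative over
the classical theory, and at least half a derivative over the results based on
Strichartz estimates. The proof uses no parametrix and no optical function. We remove
the linear effect of the metric on high frequency waves by a conjugation, and we
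control the remaining quadratic effect by an interaction Morawetz estimate.
\end{abstract}
\maketitle

\section{Introduction}

Let $\bg$ be a Lorentzian metric in $n+1$ dimensions. This paper is about the Einstein
vacuum equations
\begin{equation}\label{EVE}
\mathbf{Ric}(\bg)=0 .
\end{equation}
Their initial data are a Riemannian metric $g$ and a symmetric $2$-tensor $k$ subject
to the constraints
\begin{equation}\label{constraints}
R(g)=|k|^2-(\tr k)^2,\qquad \operatorname{div}k=d\tr k .
\end{equation}
Smooth data have a unique maximal globally hyperbolic development \cite{CBG}. We ask
which norms of the data bound its size from below. The classical answer is the
following \cite{CB,HKM}. We write $e$ and $\bmm$ for the Euclidean and Minkowski metrics.

\begin{theorem}\label{classical}
Let $s>\frac n2+1$. Data on $\R^n$ with $(g-e,k)\in H^s\times H^{s-1}$ and $g\ge ce$
have a development in wave coordinates on a slab $|t|\le T$, where $T$ depends only on
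$c>0$ and on the norm of the data. Higher Sobolev regularity persists on the same slab.
\end{theorem}

The equations are invariant under $(g,k)\mapsto(g(\rho x),\rho k(\rho x))$, and this
map preserves the homogeneous norm with $s=n/2$. We show that for $n\ge5$ every larger
exponent is sufficient.

\begin{main}
Let $n\ge5$, $s>n/2$ and $M\ge1$. There is $T=T(n,s,M)>0$ with the following property.
Let $(g,k)$ be a smooth solution of \eqref{constraints} on the unit ball
$B\subset\R^n$, with
\[
g\ge M^{-1}e,\qquad \|g\|_{H^s(B)}+\|k\|_{H^{s-1}(B)}\le M .
\]
Then its maximal development contains a region with smooth coordinates $(t,x)$, ranging
over the cone $\{t\ge0,\ |x|+2t<T\}$, in which $|\bg-\bmm|\le\frac1{10}$. The base of
the cone lies in $B$, and there $x$ is a linear function of the original coordinates.
\end{main}

\begin{remark}
No symmetry, smallness or gauge condition is imposed on the data. The proof also bounds
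the Sobolev norms of the solution, see Theorem \ref{apriori}. As in \cite{KR} and
\cite{KRS}, the result is an estimate for smooth solutions in terms of a rough norm. We
do not discuss uniqueness or continuous dependence for their rough limits.
\end{remark}

Theorem \ref{classical} rests on an energy inequality whose constant depends on
$\|\pr\bg\|_{L^1_tL^\infty_x}$. Bahouri--Chemin \cite{BC} and Tataru \cite{Ta} bounded
this norm by Strichartz estimates for rough metrics, which led to
$s>\frac{n+1}2+\frac16$ for all $n\ge3$. Klainerman and Rodnianski \cite{KR} used the
vanishing of the Ricci curvature to reach $s>2$ when $n=3$, and raised the problem of
descending towards the scaling exponent. Smith and Tataru \cite{ST} obtained
$s>\frac{n+1}2$ for general quasilinear wave equations with $n=3,4,5$; see also
\cite{QW}. For $n=3$ this is optimal for general equations \cite{Li}, and for
\eqref{EVE} in wave coordinates \cite{EL}. The bounded $L^2$ curvature theorem of
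Klainerman, Rodnianski and Szeftel \cite{KRS} reaches $s=2$ for $n=3$. Its authors
identify the loss of control of null hypersurfaces as the obstacle to going further.

The exponent $\frac{n+1}2$ for the metric has been crossed for certain equations with
cubic nonlinearities, by Bahouri--Chemin \cite{BC2} and by Ai, Ifrim and Tataru
\cite{AIT}. The latter gain a quarter of a derivative for timelike minimal surfaces.
The scaling exponent has been approached in spherical symmetry \cite{CW}, and it has
been attained for semilinear geometric equations, at first in high dimensions
\cite{Tao,RT,KS}.

Near $s=n/2$ the metric is far from Lipschitz, and the usual energy inequality is not
available. Our substitute is based on the following observation. A gravitational wave of
amplitude $h$ and frequency $\nu$, meeting a light ray at an angle $\theta$, changes the
frequency of the ray at the relative rate $\nu\theta^2h$. Along the ray the wave
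oscillates with frequency $\nu\theta^2$. Its linear effect therefore does not
accumulate. What does accumulate is quadratic, of size $\nu h^2$. We need to integrate
this only along the waves which are actually present, and not in $L^1_tL^\infty_x$. The
proof has three ingredients.
\begin{enumerate}
\item A conjugation of the paradifferential equation to the flat one, up to quadratic
errors. It is a product of flows, one for each transverse scale $r=(\nu\theta)^{-1}$.
\item A calculus for these flows which uses only norms of commutators. We never compute
the symbol of a conjugated operator.
\item An interaction Morawetz estimate, built from the conjugated velocity operators. It
gives bilinear bounds of Klainerman--Machedon type \cite{KM}, which control the
quadratic errors.
\end{enumerate}

Several of the underlying ideas are borrowed. Normal forms go back to Shatah \cite{Sh},
and their use to balance a quasilinear energy estimate is the main idea of \cite{AIT}.
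Renormalization scale by scale comes from \cite{Tao,RT}, and conjugation by flows is
familiar from \cite{We}. Interaction Morawetz estimates are due to Colliander, Keel,
Staffilani, Takaoka and Tao \cite{CKSTT}, and in bilinear form to Planchon and Vega
\cite{PV}. Ifrim and Tataru \cite{IT} used them in a bootstrap argument for cubic
quasilinear Schr\"odinger equations. Our gauge is a variant of that in \cite{AM}, and
the localization of the data follows Mao and Tao \cite{MT}.

Our result does not include the physical dimension $n=3$, nor $n=4$, nor the endpoint
$s=n/2$. The essential use of $n\ge5$ is in Lemma \ref{atom}. Localization to an angle
$\theta$ gains the factor $\theta^{(n-1)/2}$, and our argument needs $\theta^2$.

\section{Reduction to a paradifferential equation}\label{sec2}

In this section we list the steps which reduce the Main Theorem to estimates for a
linear equation. They are proved in section \ref{sec8}.

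We may assume that $s=\frac n2+10\de$ with $0<\de\le10^{-2}$, and we put
$\ep=\de/100$. We choose, in this order, a large exponent $\sigma_1=\sigma_1(n)$, a
large frequency $\la_0$, and a small $\ve>0$. Implicit constants do not depend on $\ve$.
Frequencies $\la,\mu,\nu\ge1$ and lengths $r,\rho,R$ are dyadic. We write
$f_\nu=P_\nu f$ for the Littlewood--Paley pieces, with all low frequencies in $P_1$.

\begin{itemize}
\item \emph{Localization.} It is enough to consider data on $\R^n$ with
$(g-e,k)\in H^\infty$ and $\mathcal D_s\le\ve^5$, where
$\mathcal D_\sigma=\|(g-e,k)\|_{H^\sigma\times H^{\sigma-1}}$. For these we must find a
solution on $[0,\ve]\times\R^n$ with $\bg-\bmm=O(\ve)$.

\item \emph{Gauge.} Write $\bg=-N^2dt^2+g_{ij}(dx^i+Y^idt)(dx^j+Y^jdt)$,
$V^l=g^{ij}\Gamma^l_{ij}$ and $\Phi=(\tr k,V)$. We require
\begin{equation}\label{gauge}
\pr_t\Phi=\pr_t\Phi_0+(1-N,Y),\qquad \Phi_0=e^{-t\langle D\rangle}\Phi(0).
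\end{equation}
A smooth solution in this gauge exists for a short time. It can be continued as long as
$(g-e,k)$ stays small in $H^{s-\de}\times H^{s-\de-1}$ and bounded in
$H^{\sigma_1-1}\times H^{\sigma_1-2}$. We consider it on $[0,T]$, $T\le\ve$, and put
\[
h=g-e,\qquad \bh=(h,N-1,Y),\qquad \bff=(\langle D\rangle\bh,k).
\]

\item \emph{Weights.} We measure the oscillation of the metric on $B(x,r)$, $r\le1$, by
\begin{equation}\label{eta}
\eta_r(t,x)=\frac{\ve^2r^{2\de}}{(1+t/r)^{1/2}}
+\sum_{\rho\ge r}\Big(\frac r\rho\Big)^{3/4}\sum_{\nu\ge1/\rho}(\nu\rho)^\de
[\bff_\nu(t)]_{\nu,\rho}(x),
\end{equation}
where
\[
[f]_{\nu,\rho}(x)=\nu^{\frac n4-1}\|f\|_{L^4(B(x,\rho))}
+\nu^{\frac n2-2}\sup_{B(x',\rho')\subset B(x,\rho)}\frac1{\rho'}\|f\|_{L^2(B(x',\rho'))}.
\]
The inner sum in \eqref{eta} increases with the ball. Hence, for $r\le\rho\le1$,
\begin{equation}\label{tempered}
\eta_r(x')\les\Big(1+\frac{|x-x'|}r\Big)^{3/4}\eta_r(x),\qquad
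\eta_r\les\eta_\rho\les\Big(\frac\rho r\Big)^{3/4}\eta_r .
\end{equation}
Waves of frequency $\la$ are measured in the norm
\[
\|w\|_{X_\la}=\|w\|_{L^\infty_tL^2_x}
+\ve^{-1}\sup_{1/\la\le r\le1}r^{-\frac12-\de}\|\eta_rw\|_{L^2_{t,x}} .
\]
The dual norm $X_\la^*$ is at most the $L^1_tL^2_x$ norm, and
\begin{equation}\label{dual}
\|r^{-1}\eta_r^2w\|_{X_\la^*}\le\ve^2r^{2\de}\|w\|_{X_\la},\qquad 1/\la\le r\le1 .
\end{equation}

\item \emph{Bootstrap.} For $\sigma=s$ and $\sigma=\sigma_1$ let
\[
\mathcal A_\sigma=\sup_\la\la^{\sigma-1}\|\bff_\la\|_{X_\la},\qquad
a_\la=\la^{1-\sigma}(\mathcal A_\sigma+\ve^{-1}\mathcal D_\sigma).
\]
Every statement involving $a_\la$ is made for both values of $\sigma$. By a continuity
argument the Main Theorem follows from the next estimate.
\end{itemize}

\begin{theorem}[A priori estimate]\label{apriori}
If $\mathcal A_s\le\ve^4$, then $\|\bff_\la\|_{X_\la}\les\ve^{1/2}a_\la$ for all $\la$.
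Consequently $\mathcal A_\sigma\les\ve^{-1/2}\mathcal D_\sigma$.
\end{theorem}

From now on we assume $\mathcal A_s\le\ve^4$. Bernstein's inequality then gives
$\ve^2r\les\eta_r\les\ve^2r^{2\de}$. By \eqref{tempered}, operators whose kernels decay
rapidly at scale $r$ preserve bounds by powers of $\eta_r$. We use this without comment,
and we suppress the resulting local averages in pointwise bounds. We write
$\|f\|_{x,r}=\|\langle(\cdot-x)/r\rangle^{-n-4}f\|_{L^2}$.

\begin{definition}
A function $f$ is a \emph{wave}, $f\in\bW_\nu$, if $\|f\|_{X_\nu}\les a_\nu$ and
$[f]_{\nu,r}\les(\nu r)^{-\de}\eta_r$. It is a \emph{remainder}, $f\in\bR_\nu$, if
\begin{align}
\|f\|_{L^\infty_tL^2_x}+\nu^{1/2}\|f\|_{L^2_{t,x}}&\les\ve a_\nu,\label{Ra}\\
\|f\|_{x,r}&\les\ve\nu^{1-\frac n2-2\de}\eta_r(x),\label{Rb}\\
\|f\|_{x,r}&\les\nu^{1-\frac n2}(\nu r)^{1-\de}\eta_r(x)^2.\label{Rc}
\end{align}
In both cases the bounds are required for $1/\nu\le r\le1$, and also for the derivatives
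$\nu^{-j}\pr_x^jf$.
\end{definition}

A wave satisfies
\begin{equation}\label{Wb}
|f|\les\nu(\nu r)^{-\de}\eta_r,\qquad
\|f\|_{x,r}\les\nu^{1-\frac n2}\min\{\ve^4\nu^{-10\de},(\nu r)^{1-\de}\eta_r\}.
\end{equation}
The bound \eqref{Rc} implies $|f|\les\nu\eta_{1/\nu}^2$. The bounds \eqref{Ra} and
\eqref{Rb} imply
\begin{equation}\label{small}
\|f\|_{X_\nu}\les\ve a_\nu,\qquad [f]_{\nu,r}\les\ve\nu^{-2\de}\eta_r .
\end{equation}

We now isolate the dynamical part of the metric. Let
$p(g,\xi)=(g^{ij}\xi_i\xi_j)^{1/2}$ and $\bp(\bh,\xi)=Np-Y\cdot\xi$. The operator
$p(g,D)$ has its coefficients on the left, and $\bp(\bh,D)$ is the self-adjoint part of
the analogous operator. Let $\Pi$ be $1-P_1$ times the multiplier which projects both
indices of a tensor orthogonally to $\xi$, relative to $e$. Set
\[
u=\Pi k+\tfrac i2\,p(g,D)\Pi h,\qquad u^+=u,\qquad u^-=\bar u .
\]

\begin{proposition}[Background estimates]\label{background}
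We have $u_\nu\in\bW_\nu$ and
\begin{gather}
|\bh-\bh_{<1/r}|+r|\pr_x\bh_{<1/r}|+r|\pr_tg_{<1/r}|\les\eta_r,\label{osc}\\
\bff_\nu-\sum_\pm\mathcal R_\pm(g_{\le\nu},D)u^\pm_\nu\in\bR_\nu,\label{recon}\\
\big(\pr_t+i\bp(\bh_{\le\nu},D)\big)u_\nu\in\nu\bR_\nu,\label{crude}
\end{gather}
the last two for $\nu\ge\la_0$. Here $\mathcal R_\pm(g,\xi)$ are symbols of order zero.
Their $N$ and $Y$ components vanish, and their $h$ and $k$ components take values in the
tensors $f$ with $g^{ij}\xi_if_{jl}=0$. For $\nu<\la_0$ we have $\bff_\nu\in\bR_\nu$.
\end{proposition}

For a symbol $m(\zeta,\xi)$ let $B_m(f)w$ be the bilinear multiplier in which $\zeta$ is
the frequency of $f$ and $\xi$ that of $w$. If $m$ also depends smoothly on $\bh$, we
expand it in a rapidly convergent real trigonometric series $m=\sum c_l(\bh)m_l$ and set
\[
B_{m(\bh)}(f)=\sum c_l(\bh)\circ B_{m_l}(f),\qquad c\circ B=\tfrac12(cB+Bc).
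\]
Given $\la$, let $\La$ be the largest dyadic number below $\la^{1-\ep}$. A \emph{null
operator} of frequency $\nu\le\La$ is an operator
\[
M_\nu=\sum_\pm B_{m_\pm(\bh_{\le\nu})}(u_\nu^\pm),\qquad m_\pm=N\,m'_\pm(g;\zeta,\xi).
\]
Here the matrices $m'_\pm$ are bounded, smooth at the scales $|\zeta|\sim\nu$ and
$|\xi|\sim\la$, and vanish to second order where $\pm\zeta$ is a positive multiple of
$\xi$.

Let $\psi_1(\xi)$ be a cutoff equal to $1$ for $\la/16\le|\xi|\le16\la$ and supported in
$\la/32\le|\xi|\le32\la$.

\begin{theorem}[Reduction Theorem]\label{reduction}
For each $\la\ge\la_0$ there are null operators $M_\nu$ and a function $u'$, with
Fourier support in $2^{-7}\la\le|\xi|\le2^7\la$, such that the following holds. Put
\[
\HH=-i\bp(\bh_{\le\La},D)+\sum_{\la_0\le\nu\le\La}M_\nu,\qquad L=\pr_t-\HH .
\]
Then $P_\la(u-u')$ satisfies \eqref{Ra} and \eqref{Rb}, and
\[
\|u'\|_{X_\la}+\la^{-2}\|Lu'\|_{L^\infty_tL^2_x}\les a_\la,\qquad
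\|u'(0)\|_{L^2}+\|\psi_1(D)Lu'\|_{X^*_\la}\les\ve a_\la .
\]
\end{theorem}

\section{Generalized energy estimates and the Interaction Theorem}

We call $2^{-8}\la\le|\xi|\le2^8\la$ the \emph{band}. In the linear theory all symbols
are smoothly cut off outside $2^{-10}\la\le|\xi|\le2^{10}\la$. The first theorem produces
almost conserved versions of the energy and of all Fourier multipliers.

\begin{theorem}[Conjugation Theorem]\label{conj}
There is a family $W(t)$ of invertible operators on $L^2$ with the following properties.
Let $G=W^*W$. For a bounded scalar symbol $m(\xi)$, smooth at scale $\la$, let
$\hat m=W^{-1}m(D)W$.
\begin{enumerate}
\item[(i)] Up to errors of norm $O(\la^{-20})$, the operators $W^{\pm1}$ move Fourier
supports by at most $2^{-20}\la$.
\item[(ii)] Each of $G-1$ and $\hat m-m(D)$ is a sum $\sum_{\rho\ge1/\la}\OO_\rho$, where
$\OO_\rho$ moves supports by $O(\rho)$ and $\|\OO_\rho\|\les\ve^2(\la\rho)^{-2}$.
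\item[(iii)] If $w$ has Fourier support in the band, then
\[
\|[L,\hat m]w\|_{X_\la^*}+\|(\pr_tG+G\HH+\HH^*G)w\|_{X_\la^*}\les\ve\|w\|_{X_\la}.
\]
\end{enumerate}
\end{theorem}

By (ii) and \eqref{tempered}, $G$ and $\hat m$ are bounded on $X_\la$ and on $X_\la^*$.

\begin{corollary}\label{energy}
For $\la\ge\la_0$ there is $w_\la$, with Fourier support in that of $\psi_1$, such that
$u_\la-P_\la w_\la$ satisfies \eqref{Ra} and \eqref{Rb}, and
\[
\|w_\la\|_{X_\la}\les a_\la,\qquad\|Lw_\la\|_{X_\la^*}\les\ve a_\la,\qquad
\|w_\la\|_{L^\infty_tL^2_x}\les\ve^{1/2}a_\la .
\]
\end{corollary}

\begin{proof}
Let $\psi=1$ for $\la/4\le|\xi|\le4\la$, with support in $\la/8\le|\xi|\le8\la$. Put
$w_\la=\psi_1(D)\hat\psi u'$. By (i) and (ii), the norm of $P_\la(1-\hat\psi)$ is
$O(\min\{\ve^2,\la^{-20}\})=O(\ve\la^{-10})$. This gives the first assertion. By (i),
\[
Lw_\la=\psi_1[L,\hat\psi]u'+\psi_1\hat\psi\psi_1Lu'+O_{L^\infty L^2}(\la^{-10}a_\la),
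\]
which gives the bound for $Lw_\la$, since $T\le\ve$. Finally we integrate the identity
\begin{equation}\label{enid}
\frac d{dt}\langle Gw,w'\rangle=\langle GLw,w'\rangle+\langle Gw,Lw'\rangle
+\langle(\pr_tG+G\HH+\HH^*G)w,w'\rangle
\end{equation}
with $w=w'=w_\la$.
\end{proof}

To recover the weighted part of the norm $X_\la$ we consider two waves at once. Let
$w_1,w_2$ have Fourier supports in $\la_j/32\le|\xi|\le32\la_j$, with $\la_j\ge\la_0$.
A subscript $j$ on an operator means that it belongs to $\la_j$ and acts in the variable
$x_j$. Set
\begin{gather*}
\Psi=w_1(t,x_1)\otimes w_2(t,x_2),\qquad
\mathcal B=\prod_{j=1,2}\big(\|w_j\|_{X_{\la_j}}+\|L_jw_j\|_{X^*_{\la_j}}\big),\\
\mu=\min\la_j,\qquad r_0=1/\min\La_j\sim\mu^{\ep-1},\qquad y=x_1-x_2,\\
\langle y\rangle=(r_0^2+|y|^2)^{1/2},\qquad\varpi=\langle y\rangle^{\ep-1}.
\end{gather*}
With $v=\xi/|\xi|$, the relative velocity is the multiplier $z=v_1-v_2$. Its conjugated
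version is $\hat z=\hat v_1-\hat v_2$. Unlabelled norms of functions of $(t,x_1,x_2)$ are
taken in $L^2$, and
\[
\|\Psi\|_*^2=\|\varpi^{1/2}z\Psi\|^2+\mu^{-2}\|\varpi^{1/2}\langle y\rangle^{-1}\Psi\|^2 .
\]

\begin{theorem}[Interaction Theorem]\label{interaction}
We have $\|\Psi\|_*\les\mathcal B$.
\end{theorem}

The proof needs the following form of the equivalence principle. The corrections
$\hat v_j-v_j$ are too large to be treated as errors, but they nearly agree on waves
which travel together.

\begin{theorem}[Comparison Theorem]\label{comparison}
We have $\|\varpi^{1/2}(\hat z-z)\Psi\|\les\ve\|\Psi\|_*+\mathcal B$.
\end{theorem}

\section{Angular localization and other analytic tools}

Let $\nu\les\la$, $1/\nu\le r\le1$ and $\ell=\nu r$. We say that $m(\zeta,\xi)$ is
\emph{adapted} to $(\nu,r)$ if it is supported where $|\zeta|\sim\nu$, $|\xi|\sim\la$ and
$\angle(\pm\zeta,\xi)\les1/\ell$, and if
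$|\pr_\zeta^\alpha\pr_\xi^\beta m|\les r^{|\alpha|}(\ell/\la)^{|\beta|}$.

\begin{lemma}\label{atom}
If $m$ is adapted to $(\nu,r)$, then $B_m(f)=\langle F(x),K(D)\rangle$, where $F$ and $K$
take values in a Hilbert space and
\[
\|\pr^\alpha F(x)\|\les\nu^{|\alpha|}\ell^{-2}\nu^{n/2}\|f\|_{x,r},\qquad
\|\pr^\beta K(\xi)\|\les(\ell/\la)^{|\beta|}.
\]
In particular,
\begin{equation}\label{tri}
|\langle B_m(f)w,w'\rangle|\les\ell^{-2}\nu^{n/2}
\sum_{x\in r\mathbb Z^n}\|f\|_{x,r}\|w\|_{x,r}\|w'\|_{x,r}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $f$ has frequency $O(\nu)$. The symbol of $B_m(f)$ is
$\int f(x-x')\check m(x',\xi)\,dx'$, with $\check m$ the inverse Fourier transform in
$\zeta$. The support of $m(\cdot,\xi)$ has volume $O(\nu^n\ell^{1-n})$. By Plancherel's
theorem,
\[
\|\langle x'/r\rangle^{n+4}\check m\|_{L^2_{x'}}\les\nu^{n/2}\ell^{-(n-1)/2}
\le\nu^{n/2}\ell^{-2}.
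\]
So we can take $F(x)=\nu^{n/2}\ell^{-2}\langle\cdot/r\rangle^{-n-4}f(x-\cdot)\in L^2$.
Since $K$ is smooth at the scale $\la/\ell\gtrsim1/r$, we have
$\|K(D)w\|_{x,r}\les\|w\|_{x,r}$, and \eqref{tri} follows.
\end{proof}

Now fix $r\gtrsim1/\La$ and put $\hbar=(\la r)^{-1}$. For $q=(q',q'')\in\R^{2n}$ let
$\alpha_qT$ be the conjugate of an operator $T$ by $e^{i(q'\cdot rD+q''\cdot\la x)}$. The
generators of this action are
\[
\nabla T=([rD,T],[\la x,T]).
\]
We say that $T$ has \emph{type} $\ell$ if the Fourier transform of $q\mapsto\alpha_qT$ is
supported in a ball of radius $O(\ell)$ about the origin. Such an operator moves supports
by $O(\ell/\la)$ and Fourier supports by $O(\ell/r)$. It satisfies
$\|\nabla T\|\les\ell\|T\|$. Convolution in $q$ gives a Littlewood--Paley decomposition
of any bounded operator into types.

\begin{definition}
Let $\omega$ be a constant, $\eta_r$ or $\eta_r^2$. We say that $T$ has \emph{size}
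$c\,\omega$ if $\|\omega^{-1}T\|\les c$. We write $T\in\CC^j(\omega)$ if $T$ is a sum,
over dyadic $1\le\ell\le\la^{1-\ep/2}r$, of operators of type $\ell$ and size
$\ell^{-j-\de}\omega$. The class $\bH^j(\omega)$ consists of the operators
\[
\hbar^{-1}T+T',\qquad T\in\CC^j(\omega)\ \text{scalar and skew-adjoint},\quad
T'\in\CC^{j-1}(\omega).
\]
\end{definition}

These operators move supports by less than $r$. The weight may therefore be placed on
either side, or split. Suppose that $\nabla^iT$ has size $c\,\ell^i\omega$ for all $i$,
with $\ell\les\La r$. Then the pieces of $T$ of type above $\ell$ decay rapidly, and we
treat $T$ as an operator of type $\ell$. The discarded tails are $O(\la^{-\infty})$.

Lemma \ref{atom} and \eqref{Wb} show that, for adapted $m$,
\begin{equation}\label{size}
B_m(u_\nu^\pm)\ \text{has type $\ell$, and sizes}\quad
\nu\ell^{-1-\de}\eta_r\quad\text{and}\quad\nu\ell^{-2-\de}\ve^2r^\de .
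\end{equation}

\begin{lemma}[Commutators]\label{comm}
Let $T$ be scalar of type $\ell\le\hbar^{-1}$.
\begin{enumerate}
\item[(a)] If $T'$ has type $\ell'$ and $\hbar\ell\ell'\le1$, then
\[
[T,T']=\hbar\iint\kappa(q,\tilde q)\,\alpha_q(\nabla T)\,\alpha_{\tilde q}(\nabla T')
\,dq\,d\tilde q,
\]
where $\|\kappa\|_{L^1}\les1$ and $\kappa$ decays rapidly at the scales $1/\ell$, $1/\ell'$.
\item[(b)] If $\|\nabla\OO\|\le1$, then $\|[T,\OO]\|\les\hbar\ell\|T\|$ and
\[
\|\eta_r^{-1}[T,\OO]\eta_r^{-1}\|\les\hbar\ell\|\eta_r^{-2}T\|.
\]
\item[(c)] $[\bH^2(\eta_r),\bH^2(\eta_r)]\subset\bH^1(\eta_r^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The operators $E_\beta=e^{i(\beta'\cdot x/r+\beta''\cdot D/\la)}$ are eigenvectors of
$\alpha_q$, of type $|\beta|$. They satisfy
$[E_\beta,E_\gamma]=(1-e^{i\hbar\beta\wedge\gamma})E_\beta E_\gamma$, where $\wedge$ is
the symplectic form. The function
$(1-e^{i\hbar\beta\wedge\gamma})/(\hbar\beta\wedge\gamma)$ is smooth at the scales
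$\ell,\ell'$ on the set $|\beta|\les\ell$, $|\gamma|\les\ell'$. Cutting it off and taking
its Fourier transform gives (a) for these operators. By linearity (a) holds for operators
with Schwartz symbols, and by strong approximation it holds in general.

For (b), apply (a) to the part of $\OO$ of type $(\hbar\ell)^{-1}$. A piece of $\OO$ of
larger type $\ell'$ has norm $O(1/\ell')$. Conjugation by $\eta_r^{\pm1}$ multiplies this
by at most $C(1+\hbar\ell')^{3/4}$. The sum over these pieces is $O(\hbar\ell)$.

For (c), note that a commutator of types $\ell,\ell'$ with one scalar factor gains
$\hbar\ell\ell'$ over the product. This follows from (a), and is trivial if
$\hbar\ell\ell'>1$. Hence $[\CC^2,\CC^2]\subset\hbar\CC^1$ and
$[\CC^2,\CC^1]\subset\hbar\CC^0$ when the first factor is scalar. Also
$\CC^1\CC^1\subset\CC^0$.
\end{proof}

\begin{lemma}[Flows]\label{flow}
Let $S\in\bH^3(\ve^2r^\de)$ and $|\vs|\le1$.
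\begin{enumerate}
\item[(a)] Let $\phi$ be a real function of $x$ with Lipschitz constant $A/r$, or of $D$
with Lipschitz constant $A/\la$, where $1\le A\les\log\la$. Then
\[
\|e^\phi e^{\vs S}e^{-\phi}\|\le\exp(CA\ve^2r^\de).
\]
\item[(b)] The maps $\OO\mapsto e^{-\vs S}\OO e^{\vs S}$ and
$\OO\mapsto e^{\vs S^*}\OO e^{\vs S}$ increase the norm
$\|\OO\|_{(r)}=\sum_{i\le2}\|\nabla^i\OO\|$ by at most a factor $\exp(C\ve^2r^\de)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $T$ has type $\ell$, then $\|e^\phi Te^{-\phi}-T\|\les A\hbar\ell\|T\|$. To see this,
cut physical space into cubes of side $\ell/\la$, or frequency space into cubes of side
$\ell/r$. Thus $e^\phi Se^{-\phi}$ is skew-adjoint up to $O(A\ve^2r^\de)$, which gives (a).

Write $S=\hbar^{-1}T+T'$. In both cases of (b), $\pr_\vs\OO$ is $\hbar^{-1}[\OO,T]$ plus
products of $\OO$ with $T'$ or its adjoint. Apply $\nabla^i$, $i\le2$. The term
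$\hbar^{-1}[\nabla^i\OO,T]$ generates a unitary conjugation. All other terms are
$O(\ve^2r^\de\|\OO\|_{(r)})$, by Lemma \ref{comm}(b) and because $T\in\CC^3$ and
$T'\in\CC^2$.
\end{proof}

\section{Proof of the Conjugation Theorem}\label{sec5}

\subsection{The intermediate operators}
We first decompose $\HH$. By \eqref{recon} and Taylor's formula, for $\nu\le\La$,
\[
-i\bp(\bh_{\le\nu},D)+i\bp(\bh_{<\nu},D)+M_\nu=A_\nu+Q_\nu,\qquad
A_\nu=\frac\la\nu M_\nu'+M_\nu .
\]
Here $\frac\la\nu M'_\nu$ has the symbol
$-\frac i2N\big(\pr_gp(g,\xi)+\pr_gp(g,\xi+\zeta)\big)$, applied to the expression for
$h_\nu$ given by \eqref{recon}. It is scalar and skew-adjoint. We have
$\pr_gp\cdot h=-h(\xi,\xi)/2p$, with indices raised by $g$, and $h(\zeta,\cdot)=0$.
Therefore $M'_\nu$ is a null operator.

The operator $Q_\nu$ collects the remainders and the quadratic terms. It is scalar and
skew-adjoint, and at the scale $r=1/\nu$ it has type $1$ and size $\la\eta_r^2$. For
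$\nu<\la_0$ we take $A_\nu=M_\nu=0$.

Let $\chi=1$ on $[0,4]$ and $\chi=0$ beyond $5$. Define $A_\nu^r$ by multiplying the
symbols of $A_\nu$ by $\chi(\nu r\angle(\pm\zeta,\xi+\zeta/2))$. This preserves
skew-adjointness, and $A_\nu^r=A_\nu$ if $\nu r\le1$. For $(2\La)^{-1}\le r\le1$ set
\[
\HH_r=-i\bp(\bh_{<1/r},D)+\sum_{\nu<1/r}M_\nu+\sum_{1/r\le\nu\le\La}A^r_\nu ,
\qquad\text{and}\quad\HH_2=-i|D| .
\]
For the smallest $r$ this is $\HH$.

The symbols of $A^r_\nu$ are $\frac\la\nu\ell^{-2}$ and $\ell^{-2}$ times adapted ones.
For $\nu<1/r$, the operator $rM_\nu$ has size
$\nu r\eta_{1/\nu}\les(\nu r)^{1/4}\eta_r$. So \eqref{size} gives
\begin{equation}\label{Hr}
r\big(\HH_r+i\bp(\bh_{<1/r},D)\big)\in\bH^2(\eta_r).
\end{equation}
For $r<1$ we have
\[
\HH_r-\HH_{2r}=J_r+Q_{1/2r},\qquad J_r=\sum_{\nu\ge1/r}(A_\nu^r-A_\nu^{2r}).
\]
For $r=1$ we put $J_1=0$. Since $\eta_1\sim\ve^2$, Lemma \ref{atom} and \eqref{Wb} show
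that $\HH_1-\HH_2\in\bH^1(\eta_1^2)$.

\subsection{The generators}
The symbols of $J_r$ are supported at angles $\sim1/\ell$. There the function
\[
\Omega_\pm=N\big(p(g,\xi+\zeta)-p(g,\xi)\mp p(g,\zeta)\big)
\]
has modulus $\sim\nu\ell^{-2}$, and it is smooth at the scales of an adapted symbol.
Define $S_r$ by dividing the symbols of $J_r$ by $i\Omega_\pm$, and by evaluating the
coefficients at $g_{<1/r}$. The lapse cancels in this quotient, and the shift does not
occur. We shall therefore never need their time derivatives.

Taking adjoints replaces $(\pm,\zeta,\xi)$ by $(\mp,-\zeta,\xi+\zeta)$, and this changes
the sign of $\Omega$. Hence the part of $S_r$ which comes from $M'_\nu$ is scalar and
skew-adjoint. By \eqref{size}, the two parts of the $\nu$-th term of $S_r$ have size
$\Theta\eta_r$, with
\[
\Theta=\hbar^{-1}\ell^{-2-\de}\qquad\text{and}\qquad\Theta=\ell^{-1-\de}
\]
respectively. They also have size $\Theta\ell^{-1}\ve^2r^\de$. Thus
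\begin{equation}\label{Sr}
S_r\in\bH^2(\eta_r)\cap\bH^3(\ve^2r^\de).
\end{equation}

\begin{proposition}\label{step}
For $0\le\vs\le1$ let
\[
L_{r,\vs}=\pr_t-(1-\vs)\HH_r-\vs\HH_{2r},\qquad
Q_{r,\vs}=\HH_r-\HH_{2r}-[L_{r,\vs},S_r].
\]
Then $rQ_{r,\vs}\in\bH^1(\eta_r^2)$ on a neighborhood of the band.
\end{proposition}

\begin{proof}
Write $\bh_*=\bh_{<1/r}$ and $\bp(\bh_*,D)=\sum b_j(\bh_*)\circ p_j(D)$. By \eqref{Hr},
\eqref{Sr} and Lemma \ref{comm}(c), it remains to consider
\[
[\pr_t+i\bp(\bh_*,D),S_r]-J_r .
\]
The part of this operator which comes from the $M_\nu'$ is scalar and skew-adjoint. It is
therefore enough to show that each term $c\circ B(u_\nu^\pm)$ of $S_r$, of size
$\Theta\eta_r$, produces errors of type $\ell$ and size $\nu\Theta\eta_r^2$. In other
words, each error may cost a factor $\nu\eta_r$. By \eqref{osc}, $\nabla b_j$ and
$\nabla c$ have type $1$ and size $\eta_r$. The errors are the following.
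\begin{itemize}
\item The commutator falls on $c$. Both $\pr_tc$ and $[p_j(D),c]$ have size $\eta_r/r$.
So does $[p_j(D),b_j]$, which allows us to place $b_j$ on the left.
\item The term $[b_j,B]p_j(D)$ costs $\hbar\ell\eta_r\la=\nu\eta_r$, by Lemma
\ref{comm}(a).
\item In $B(\pr_tu_\nu)$ we replace $\pr_tu_\nu$ by $-i\sum b_jp_j(D)u_\nu$. By
\eqref{crude}, \eqref{Rc} and \eqref{osc}, the difference has norm $\|\cdot\|_{x,r}$ at
most $C\nu\eta_r\cdot\nu^{1-n/2}\ell^{1-\de}\eta_r$. By Lemma \ref{atom} this costs
$\nu\eta_r$. For $u^-_\nu$ we use the conjugate equation.
\item We replace $B(b_jp_j(D)u_\nu)$ by $b_jB(p_j(D)u_\nu)$. This inserts the factor
$b_j(x-x')-b_j(x)$ in the proof of Lemma \ref{atom}, and it costs $\nu\eta_r$.
\item We move $c$ to the left of $B(p_j(D)u_\nu)$ and $[p_j(D),B]$. These operators have
size $\nu\Theta\eta_r$, and the commutator gains $\hbar\ell\eta_r\le\eta_r$.
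\end{itemize}
What is left has all its coefficients on the left, and its symbol is $i\Omega_\pm(\bh_*)$
times that of $S_r$. This is $J_r$, with coefficients evaluated at $\bh_*$ instead of
$\bh_{\le\nu}$ and placed on the left. The terms of $J_r$ have size at most
$\nu\Theta\eta_r$, and both changes gain $\eta_r$.
\end{proof}

\subsection{End of the proof}
Let $W_{r,\vs}=e^{-\vs S_r}e^{-S_{r/2}}e^{-S_{r/4}}\cdots$, a finite product, and let
$W=W_{1,1}$. We have
$\pr_\vs(e^{\vs S_r}L_{r,\vs}e^{-\vs S_r})=e^{\vs S_r}Q_{r,\vs}e^{-\vs S_r}$. Hence
\begin{equation}\label{conjid}
W^{-1}(\pr_t+i|D|)W=L+\sum_r\int_0^1W_{r,\vs}^{-1}Q_{r,\vs}W_{r,\vs}\,d\vs .
\end{equation}

Apply Lemma \ref{flow}(a) with $\phi(D)$ and $A=2^{30}\log\la$. The flows lose a factor
$\la^{C\ve^2}$, while $\phi$ may vary by $2^{10}\log\la$ over a distance $2^{-20}\la$.
This proves (i), also for the partial products. In particular the cutoffs outside the
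band cause only errors $O(\la^{-10})$. These are acceptable in (iii), since $T\le\ve$.

Next take for $\phi$ the logarithm of a local average of $\eta_r$. We find that
\begin{equation}\label{weighted}
W_{r,\vs}^{\pm1}\ \text{and their adjoints are bounded on}\ L^2(\eta_r^2dx).
\end{equation}

Let $m_{r,\vs}=W_{r,\vs}\hat mW_{r,\vs}^{-1}$ and
$G_{r,\vs}=(W_{r,\vs}^{-1})^*GW_{r,\vs}^{-1}$. They are obtained from $m(D)$ and $1$ by
the flows at the scales $1,\frac12,\dots,r$, in this order. The norm $\|\cdot\|_{(r)}$
decreases when $r$ does. So Lemma \ref{flow}(b) bounds both operators in that norm.

The differences $m_{r,\vs}-m(D)$ and $G_{r,\vs}-1$ obey the same flows, with the sources
$[m(D),S_r]$ and $S_r+S_r^*$. These are $O(\ve^2r^\de)$ in $\|\cdot\|_{(r)}$. Thus
$\hat m-m(D)$ and $G-1$ are $O(\ve^2)$, together with two commutators with $\la x$. A
Littlewood--Paley decomposition in $q''$ gives (ii).

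The operator $\pr_t+i|D|$ commutes with $m(D)$ and conserves the $L^2$ norm. So
\eqref{conjid} gives
\begin{align*}
[L,\hat m]&=-\sum_r\int_0^1W_{r,\vs}^{-1}[Q_{r,\vs},m_{r,\vs}]W_{r,\vs}\,d\vs,\\
\pr_tG+G\HH+\HH^*G&=\sum_r\int_0^1W_{r,\vs}^*
(G_{r,\vs}Q_{r,\vs}+Q_{r,\vs}^*G_{r,\vs})W_{r,\vs}\,d\vs .
\end{align*}
In both formulas the middle factor equals $r^{-1}\eta_r\OO\eta_r$ with $\|\OO\|\les1$.
For the scalar skew-adjoint part of $Q_{r,\vs}$ this is Lemma \ref{comm}(b). For the other
part it holds because $m_{r,\vs}$ and $G_{r,\vs}$ remain bounded after conjugation by
$\eta_r^{\pm1}$, as in the proof of that lemma. By \eqref{weighted}, the $r$-th term maps
$X_\la$ to $X_\la^*$ with norm $O(\ve^2r^{2\de})$. Summing in $r$ proves (iii). \qed

\section{Proof of the Comparison and Interaction Theorems}

In this section $S_r=S_{r,1}+S_{r,2}$, and $W_{r,\vs}$ is the product of the two flows. We
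put $S_{r,j}=0$ for $r<1/\La_j$. We write $\eta_r$ for the sum of $\eta_r(x_j)$ over those
$j$ with $r\ge1/\La_j$. Then
\begin{equation}\label{kato2}
\|\eta_r\Psi\|\les r^{\frac12+\de}\mathcal B .
\end{equation}
Functions of $y$ which are smooth at scale $r_0$ preserve the bands up to negligible
errors.

\subsection{Proof of the Comparison Theorem}
We first show that, for $r\ge r_0$ and any $\Xi$ with Fourier support in the bands,
\begin{equation}\label{tidal}
\|[z,S_r]\Xi\|+\frac1r\|[y,S_r]\Xi\|\les\ve^2r^{2\de}\|z\Xi\|+\frac1r\|\eta_ry\Xi\|
+\Big(\frac{r_0}r\Big)^{1/2}\|\eta_r\Xi\| .
\end{equation}

The $\nu$-th term of $S_{r,j}$ contributes an operator of size $\ell^{-1-\de}\eta_r$ to
$[v_j,S_{r,j}]$ and to $r^{-1}[x_j,S_{r,j}]$. So we may discard the terms with
$\ell>(r/r_0)^{1/2}$. The others are present for both values of $j$.

The part which comes from $M_\nu$ contributes $\hbar\ell^{-\de}\eta_r$, where
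$\hbar\le r_0/r$. At the same cost we may replace the symbol of the other part by its
leading term as $|\zeta|/|\xi|\to0$, since the relative error is $\nu/\la_j$. This leading
term is homogeneous of degree one in $\xi$, and it does not depend on $\la_j$. Again at
the same cost we replace commutators by Poisson brackets.

By Lemma \ref{atom}, we are left with operators
\[
\langle F(x_1),K(v_1)\rangle-\langle F(x_2),K(v_2)\rangle
=\langle F(x_1)-F(x_2),K(v_1)\rangle+\langle F(x_2),K(v_1)-K(v_2)\rangle,
\]
where $\ell\|F\|+r\|\pr F\|\les\ell^{-\de}\eta_r$ and $\|\pr^\beta K\|\les\ell^{|\beta|}$.
The second term on the right is bounded by the first term of \eqref{tidal}. In the first
we use $\|F(x_1)-F(x_2)\|\les\ell^{-\de}\eta_r|y|/r$, and commute $y$ with $K(v_1)$. The
commutator contributes $\ell^{-\de}\eta_r\ell/(\la_1r)$, and
$\ell/(\la_1r)\le(r_0/r)^{1/2}$. This proves \eqref{tidal}.

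Now take a partition of unity $\chi_R(y)$ subordinate to the regions
$\langle y\rangle\sim R$, $R\ge r_0$. The region $|y|\gtrsim1$ contributes
$O(\|\Psi\|)=O(\mathcal B)$. So fix $R\le1$, and put $\Xi=\chi_R\Psi$,
$\Xi_{r,\vs}=W_{r,\vs}\Xi$ and
\[
d_r=\sup_\vs\big(\|[z,S_r]\Xi_{r,\vs}\|+r^{-1}\|[y,S_r]\Xi_{r,\vs}\|\big),\qquad
d=\sum_rd_r .
\]
Duhamel's formula for the flows gives
\begin{equation}\label{duh}
\|z\Xi_{r,\vs}-W_{r,\vs}z\Xi\|+r^{-1}\|y\Xi_{r,\vs}-W_{r,\vs}y\Xi\|\les d .
\end{equation}
For $r\le R$ we have $d_r\les r^{1/2+\de}\mathcal B$, by \eqref{Sr}, \eqref{weighted} and
\eqref{kato2}. For $r>R$ we insert \eqref{duh} in \eqref{tidal} and use $|y\Xi|\les R|\Psi|$.
This gives
\[
d_r\les\ve^2r^{2\de}(\|z\Xi\|+d)+(R/r)^{1/2}r^{\frac12+\de}\mathcal B .
\]
We sum in $r$ and absorb $d$. By \eqref{duh},
\[
\|(\hat z-z)\chi_R\Psi\|\les d\les\ve^2\|z\chi_R\Psi\|+R^{1/2}\mathcal B .
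\]
After multiplication by $R^{(\ep-1)/2}$ and square summation in $R\le1$, the right side
is $O(\ve^2\|\Psi\|_*+\mathcal B)$.

It remains to commute $\chi_R$ with $\hat v_j-v_j=\sum\OO_\rho$. By Theorem
\ref{conj}(ii), for $\rho\ll R$,
\[
\|[\chi_R,\OO_\rho]\Psi\|\les\frac{\ve^2}{\la_j\rho}\,\frac1{\mu R}
\|1_{\langle y\rangle\sim R}\Psi\| .
\]
For $\rho\gtrsim R$,
\[
R^{\frac{\ep-1}2}\|[\chi_R,\OO_\rho]\Psi\|
\les\frac{\ve^2R^{\frac{\ep-1}2}}{(\mu\rho)^2}\|1_{|y|\les\rho}\Psi\|
\les\frac{\ve^2\|\Psi\|_*}{(\mu R)^{1/2}(\mu\rho)^{1/2}} .
\]
Both contributions sum to $O(\ve^2\|\Psi\|_*)$. \qed

\subsection{The flat commutator}
Let $a(y)$ be $\langle y\rangle^{1+\ep}$ times a compactly supported cutoff equal to $1$
on the unit ball. Its gradient $\pr a$ is bounded. Let $H_0=|D_1|+|D_2|$.

\begin{lemma}\label{flat}
If $\la_0$ is large, there are constants $c,C>0$ such that
\[
\re\int\langle z\Psi,i[H_0,\pr a]\Psi\rangle\,dt\ge c\|\Psi\|_*^2-C\|\Psi\|^2.
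\]
Moreover $\|\varpi^{-1/2}[H_0,\pr a]\Psi\|\les\|\Psi\|_*$.
\end{lemma}

\begin{proof}
The region $|y|\ge1$ contributes $O(\|\Psi\|^2)$, so we ignore the cutoff. Put
$\mathcal M=\sum_j(1-v_j\otimes v_j)/|\xi_j|$. The symbol of $i[H_0,\pr_ja]$ is
\[
\pr_{jl}a\,z_l-\tfrac i2\,\pr_{jlm}a\,\mathcal M_{lm}+O(\mu^{-2}\langle y\rangle^{\ep-3}).
\]
This gives the second assertion. Each further order in the symbolic calculus gains
$(\mu r_0)^{-1}\sim\mu^{-\ep}$.

Since $\pr^2a\gtrsim\varpi$, the first term contributes at least
$c\|\varpi^{1/2}z\Psi\|^2$. The third contributes $O(\mu^{-\ep}\|\Psi\|_*^2)$. The real
part of the contribution of the second is a commutator. Up to an error of the same size,
it is the quadratic form with symbol $b=-\frac14(\mathcal M_{lm}\pr_l\pr_m)^2a$.

Now $\mathcal M=(|\xi_1|^{-1}+|\xi_2|^{-1})(1-v_1\otimes v_1)+O(|z|/\mu)$. Let
$\Delta_\perp$ be the Laplacian in the $d=n-1$ directions orthogonal to $v_1$. With
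$2q=1+\ep$ and $\tau=(r_0^2+(y\cdot v_1)^2)/\langle y\rangle^2$, a direct computation gives
\begin{multline*}
-\Delta_\perp^2a=4q(1-q)\langle y\rangle^{\ep-3}\big[(2q+d-2)(2q+d-4)\\
+4(2-q)(2q+d-4)\tau+4(2-q)(3-q)\tau^2\big].
\end{multline*}
All three terms are positive. Hence $b\ge\mu^{-2}\langle y\rangle^{\ep-3}(c-C|z|^2)$. The
term with $|z|^2$ contributes $O(\mu^{-\ep}\|\Psi\|_*^2)$. By the sharp G\aa rding
inequality \cite[Theorem 18.6.7]{Ho}, the inequality between symbols passes to quadratic
forms with the same error. For large $\la_0$ these errors are absorbed.
\end{proof}

\subsection{Proof of the Interaction Theorem}
Let $L$ be $\pr_t$ minus the sum of the two operators $\HH$, and let $G=G_1G_2$. The
functional
\[
I(t)=\re\langle G\hat z\Psi,\pr a\,\Psi\rangle
\]
is $O(\mathcal B^2)$. We differentiate it by \eqref{enid}. One term contains $[L,\pr a]$.
Each of the others is bounded by an integral
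$\iint|E(x_1)||w(x_1)||w'(x_2)||w''(x_2)|$, or by the same with the variables exchanged.
Here $E\in X_{\la_1}^*$, $w\in X_{\la_1}$ and $w',w''\in L^\infty_tL^2_x$, with bounds
supplied by Theorem \ref{conj}. Therefore
\begin{equation}\label{virial}
\Big|\re\int\langle G\hat z\Psi,[L,\pr a]\Psi\rangle\,dt\Big|\les\mathcal B^2 .
\end{equation}

By Theorem \ref{conj}(ii), $G-1$ has norm $O(\ve^2)$ on $L^2(\varpi)$. The Comparison
Theorem thus gives
\begin{equation}\label{m1}
\|\varpi^{1/2}(G\hat z-z)\Psi\|\les\ve\|\Psi\|_*+\mathcal B .
\end{equation}
We claim that also
\begin{equation}\label{m2}
\|\varpi^{-1/2}\big([L,\pr a]-i[H_0,\pr a]\big)\Psi\|\les\ve\|\Psi\|_*+\mathcal B .
\end{equation}

Write $\pr_\xi\bp-v=\sum b_l(\bh)q_l(v)$ with $b_l(0)=0$. Let $b_{l,j}$ be the value of
$b_l(\bh_{\le\La_j})$ at $x_j$. The leading part of the operator in \eqref{m2} is
\[
\pr^2a\sum_l\big((b_{l,1}-b_{l,2})q_l(v_1)+b_{l,2}(q_l(v_1)-q_l(v_2))\big).
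\]
The second term contains the factors $b_{l,2}=O(\ve)$ and $z$. In the first,
$|b_{l,1}-b_{l,2}|\les\eta_R$ where $\langle y\rangle\sim R\le1$, by \eqref{osc}. By
\eqref{kato2} it contributes $\sum_RR^{(\ep-1)/2}\|\eta_R\Psi\|\les\mathcal B$.

The rest of the expansion is $O(\ve\mu^{-1}\langle y\rangle^{\ep-2})$, which contributes
$O(\ve\|\Psi\|_*)$. There remain the terms of order zero in $\HH$, including those due to
the symmetrization of $\bp$. Their symbols are smooth at scale $\la_j$ and are
$O(\La_j\eta_{1/\La_j})$. Their commutators with $\pr a$ are therefore
$O(\varpi\eta_{r_0})$. This proves \eqref{m2}.

Combining \eqref{virial}, \eqref{m1} and \eqref{m2} with Lemma \ref{flat}, we get
\[
\|\Psi\|_*^2\les\mathcal B^2+(\ve\|\Psi\|_*+\mathcal B)(\|\Psi\|_*+\mathcal B),
\]
and the theorem follows. \qed

\section{Proof of the a priori estimate; Theorem \ref{apriori}}

Let $\phi_\la=P_\la w_\la$ for $\la\ge\la_0$, and $\phi_\la=0$ otherwise. By Proposition
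\ref{background} and Corollary \ref{energy},
\begin{equation}\label{dec}
\bff_\la=\sum_\pm\mathcal R_\pm(g_{\le\la},D)\phi^\pm_\la+E_\la,
\end{equation}
where $E_\la$ satisfies \eqref{small} and
$\|\phi_\la\|_{L^\infty L^2}\les\ve^{1/2}a_\la$. It remains to prove that
\begin{equation}\label{goal}
\|\eta_r\phi_\la\|_{L^2_{t,x}}\les\ve^2r^{\frac12+\de}a_\la,\qquad1/\la\le r\le1 .
\end{equation}

We first derive a bilinear estimate. Let $f$ have frequency $O(\nu)$, and let $\omega$ be
a unit vector. The hyperplanes orthogonal to $\omega$ have dimension at least $4$. On
them we apply the inequalities of Hardy and Sobolev. Together with Bernstein's inequality
they give
\[
\sup_{x,\rho}[f]_{\nu,\rho}(x)\les\nu^{\frac n2-2}\|\omega\wedge\pr f\|_{L^2}.
\]
Take $\omega=\xi_2/|\xi_2|$ and integrate the square against $|\hat w(\xi_2)|^2d\xi_2$.
Since $|\omega\wedge\xi_1|\le|\xi_1||z|$, we obtain
\[
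\sup_{x,\rho}[f]_{\nu,\rho}(x)\,\|w\|_{L^2}\les\nu^{\frac n2-1}\|z(f\otimes w)\|_{L^2}.
\]

Let $(\la_1,\la_2)=(\nu,\la)$ and $\rho\ge r_0$. Cover $\R^n$ by boundedly overlapping
balls of radius $\rho$. For each ball take a Schwartz bump function $\chi$, at least $1$
on the double of the ball and with Fourier support in $|\xi|\le1/\rho$. Apply the last
inequality to $\chi\phi_\nu$ and $\chi\phi_\la$, and sum the squares over the balls. The
commutators of $z$ with the bumps are $O((\mu\rho)^{-1})$, so they are controlled by the
second part of $\|\cdot\|_*$. The Interaction Theorem gives
\[
\big\|[\phi_\nu]_{\nu,\rho}\,\phi_\la\big\|_{L^2_{t,x}}
\les\nu^{\frac n2-1}\rho^{\frac{1-\ep}2}\|w_\nu\otimes w_\la\|_*
\les\ve^4\nu^{-10\de}\rho^{\frac{1-\ep}2}a_\la .
\]
If $1/\mu\le\rho<r_0$, we use this estimate at the scale $r_0\les\nu^{\ep}\rho$. Hence
\begin{equation}\label{bilinear}
\big\|[\phi_\nu]_{\nu,\rho}\,\phi_\la\big\|_{L^2_{t,x}}
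\les\ve^4\nu^{-9\de}\rho^{1/2}a_\la,\qquad\rho\ge\max\{1/\nu,1/\la\}.
\end{equation}
The kernels of $\mathcal R_\pm$ decay rapidly at scale $1/\nu$. So \eqref{bilinear} also
holds with $\mathcal R_\pm\phi_\nu^\pm$ in place of $\phi_\nu$.

We now insert \eqref{dec} in the definition \eqref{eta}. The first term of $\eta_r$
satisfies \eqref{goal} by direct integration. The terms with $\rho>1$ are
$O(\ve^4r^{3/4})$. For $r\le\rho\le1$, \eqref{bilinear} and \eqref{small} give
\[
\sum_{\nu\ge1/\rho}(\nu\rho)^\de\big\|[\bff_\nu]_{\nu,\rho}\,\phi_\la\big\|_{L^2_{t,x}}
\les\ve^4\rho^{\frac12+\de}a_\la+\ve\|\eta_\rho\phi_\la\|_{L^2_{t,x}}
\les\ve^2\rho^{\frac12+\de}a_\la .
\]
Since $\frac12+\de<\frac34$, summation against $(r/\rho)^{3/4}$ proves \eqref{goal}. \qed

\section{Proof of the reduction steps}\label{sec8}

\subsection{Localization}
Make a linear change of coordinates so that $g(0)=e$, and rescale by a small factor $\rho$.
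On the ball $B_3$ of radius $3$, the norm of $(g-e,k)$ in $H^s\times H^{s-1}$ is now at
most $C(M)\rho^{10\de}\le\ve^6$. We extend these data from $B_1$ to $\R^n$ by the method
of \cite{MT}.

In the unknowns $h-e\tr_eh$ and $k-e\tr_ek$, the linear part $\CC_1$ of the constraints
consists of the double divergence and the divergence. The rest, $\CC_2$, is a smooth map
from a neighborhood of zero in $H^s\times H^{s-1}$ to $H^{s-2}\cap L^1$. It vanishes to
second order at zero.

Let $\chi$ be a bump function of integral $1$ on a small spherical cap. Put
$K^{ij}=\chi(x/|x|)x^ix^j|x|^{-n}$ and $K^i=\pr_jK^{ij}$. Then $\pr_iK^i$ is the Dirac
mass. Hence
\[
(f,f^j)\mapsto\big(K^{ij}*f,\ K^i*f^j+K^j*f^i-K^{ij}*\pr_lf^l\big)
\]
is a right inverse of $\CC_1$. Its symbols are homogeneous of degrees $-2$ and $-1$. Since
$n\ge5$, they are locally square integrable, and so the operator maps
$H^{\sigma-2}\cap L^1$ to $H^\sigma\times H^{\sigma-1}$.

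Cut $\{|x|\ge1\}$ smoothly into finitely many narrow sectors, and use on each of them a
cap which points outwards. This gives a right inverse $\mathcal S$ which preserves the
property of vanishing on $B_1$. Let $U$ be the data times a cutoff supported in $B_3$ and
equal to $1$ on $B_2$. By the contraction principle, the equation
\[
w=-\mathcal S\big(\CC_1U+\CC_2(U+w)\big)
\]
has a solution of size $O(\ve^6)$ which vanishes on $B_1$. The difference quotients of
$w$ and of its derivatives solve linear equations with the same invertible operator. So
$w\in H^\infty$, and $U+w$ is the required extension.

Suppose that the extension has a development on $[0,\ve]\times\R^n$ with
$\bg-\bmm=O(\ve)$. Then the cone $|x|+2t<\ve$ is a globally hyperbolic development of its
base, which lies in $B_1$. It therefore embeds in the maximal development of the original
data \cite{CBG}. Undoing the scaling gives the Main Theorem.

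\subsection{The gauge and the continuity argument}
The evolution equations are
\begin{equation}\label{ADM}
\begin{aligned}
\pr_tg&=-2Nk+\mathcal L_Yg,\\
\pr_tk&=-\operatorname{Hess}N+N(\operatorname{Ric}+k\tr k-2k\cdot k)+\mathcal L_Yk,
\end{aligned}
\end{equation}
where
\begin{equation}\label{Ric}
\operatorname{Ric}_{ij}=-\tfrac12g^{ab}\pr_a\pr_bg_{ij}+g_{l(i}\pr_{j)}V^l+\mathcal Q_{ij}.
\end{equation}
Here $\mathcal Q$ is a sum of contractions of $\pr g\otimes\pr g$ with $g^{-1}$. From
\eqref{ADM} and \eqref{constraints} we get
\begin{equation}\label{ell}
\begin{aligned}
(\pr_t-Y\cdot\pr)\tr k&=-\Delta_gN+N|k|^2,\\
(\pr_t-Y\cdot\pr)V^l&=\Delta_gY^l+2Nk^{ij}\Gamma^l_{ij}-2k^{il}\pr_iN
+g^{il}(\tr k\,\pr_iN-N\pr_i\tr k),
\end{aligned}
\end{equation}
with $\Delta_g$ the scalar Laplacian. Under \eqref{gauge}, this is a linear elliptic
system for $(N-1,Y)$. For small $(h,k)$ its operator is a small perturbation of
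$\pm(1-\Delta)$ on $H^{s-\de}$, and at $t=0$ also on $H^s$. It is thus invertible there,
and by elliptic regularity it is invertible on all higher Sobolev spaces.

To construct the gauge near a given slice, take the smooth development of that slice from
Theorem \ref{classical}. We look for embeddings $\iota_t(x)=(t,x)+\psi_t(x)$ with
$\psi_t\in H^{n+2}$. The map $(t,\psi)\mapsto\Phi\in H^n$ is smooth, and $N,Y$ are the
normal and tangential parts of $\pr_t\iota_t$. So \eqref{gauge} is an affine equation for
$\pr_t\psi_t$. Its linear part $H^{n+2}\to H^n$ depends smoothly on $(t,\psi)$, and we
have just seen that it is invertible at the given slice.

Thus \eqref{gauge} is an ordinary differential equation in $H^{n+2}$. Its time of
existence is bounded below in terms of one fixed Sobolev norm of the data on the slice.
We choose $\sigma_1$ accordingly. The components of $\Phi$ determine
$g^{ij}\pr_i\pr_j\iota$ up to terms of lower order. Elliptic regularity and
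\eqref{gauge} then show, by induction, that $\psi$ is smooth in $t$ with values in
$H^\infty$.

The quantity $\mathcal A_s$ is continuous in $T$, and its limit as $T\to0$ is $O(\ve^5)$.
Theorem \ref{apriori} improves the bound $\ve^4$ to $C\ve^{9/2}$, and it bounds
$\mathcal A_{\sigma_1}$. The solution therefore reaches $T=\ve$, with $\bh=O(\ve^4)$.

\subsection{Products}
Below $b$ stands for a smooth function of $\bh$. A bilinear multiplier has \emph{order
zero} if its symbol is bounded and smooth at the natural scales on each dyadic block of
the two inputs and the output.

\begin{lemma}\label{products}
Suppose that $f_\nu,f'_\nu\in\bW_\nu$ for all $\nu$.
\begin{enumerate}
\item[(a)] $\nu P_\nu(b(\bh)-b(0))\in\bW_\nu$.
\item[(b)] If $m$ has order zero, then $P_\nu B_m(f)f'\in\nu\bR_\nu$.
\item[(c)] $P_\nu(b(\bh)f)-b(\bh_{\le\nu})f_\nu\in\bR_\nu$. In particular
$P_\nu(b(\bh)f)\in\bW_\nu$.
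\end{enumerate}
\end{lemma}

\begin{proof}
(a) By definition $\bff_\nu\in\bW_\nu$. Write $b(\bh)-b(0)=\sum_\mu c_\mu\bh_\mu$, where
$c_\mu=\int_0^1b'(\bh_{<\mu}+\tau\bh_\mu)d\tau$ is bounded and smooth at scale $1/\mu$.
For $\mu\ge\nu$, the $\mu$-th term satisfies the required bounds with a gain $\nu/\mu$.
For $\mu<\nu$, the projection $P_\nu$ gains an arbitrary power of $\mu/\nu$. By
\eqref{tempered} the change of scale loses only a fixed power.

(b) By \eqref{Wb} and \eqref{tempered},
$\sum_{\mu\les\nu}|f_\mu|\les\nu\eta_{1/\nu}$. The terms with a low frequency factor are
therefore bounded by $\nu\eta_{1/\nu}$ times a wave of frequency $\sim\nu$. Then
\eqref{Ra} follows from the definition of $X_\nu$, and \eqref{Rb}, \eqref{Rc} follow from
\eqref{Wb}.

For two factors of frequency $\mu\gg\nu$, the same argument gives \eqref{Ra} with
$\frac\mu\nu a_\mu$ in place of $a_\nu$. This is summable, because $\sigma>2$. For the
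local bounds we place both factors in $L^4$:
\[
\|f_\mu f'_\mu\|_{x,r}\les\mu^{2-\frac n2}\eta_r\min\{\eta_r,\ve^4\mu^{-10\de}\}.
\]
This is summable, because $n>4$.

(c) Decompose $b$ into frequencies. The low frequencies give a commutator with $P_\nu$.
This commutator, and the contribution of the other frequencies, are $\nu^{-1}$ times a
multiplier of order zero applied to $\langle D\rangle(b-b(0))$ and $f$. Now use (a) and
(b). Finally, $P_{\ll\nu}b(\bh)-b(\bh_{\le\nu})=O(\eta_{1/\nu})$.
\end{proof}

\subsection{Proof of the Background estimates}
The lemma gives $u_\nu\in\bW_\nu$ and $\pr_tg_\nu\in\bW_\nu$. Then \eqref{osc} follows
from \eqref{Wb} and \eqref{tempered}. By \eqref{gauge}, and since $t\le\ve$,
\[
\|P_\nu\Phi\|_{L^2}+\|P_\nu\Phi_0\|_{L^2}\les\ve a_\nu(1+t\nu)^{-1}.
\]
Hence both are in $\bR_\nu$. This is the purpose of the first term in \eqref{eta}.

Let $\vartheta=\log\det g$. We use \eqref{gauge} and \eqref{ell}, and the trace of
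\eqref{Ric} together with the first constraint. They show that
\[
(g^{ij}\pr_i\pr_j-1)(N-1,Y)\qquad\text{and}\qquad g^{ij}\pr_i\pr_j\vartheta
\]
are sums of terms $b\,\pr\Phi$, $b\,\pr_t\Phi_0$, and terms quadratic in $(\pr\bh,k)$. By
the lemma, the $\nu$-th pieces of all these lie in $\nu\bR_\nu$. We apply $P_\nu$ and
invert the symbol on the left. All commutators are covered by the lemma. We conclude that
\begin{equation}\label{ellrem}
\nu(N-1)_\nu,\quad\nu Y_\nu,\quad\pr\vartheta_\nu\ \in\bR_\nu,
\end{equation}
the last for $\nu>1$. For $\nu<\la_0$, integration of \eqref{ADM} in time gives
\eqref{Ra} for $h_\nu$, $k_\nu$ and $\vartheta_\nu$. At these frequencies \eqref{Rb} and
\eqref{Rc} hold because $\eta_r\sim\ve^2$.

Next, $g^{ij}\pr_ih_{jl}=g_{lm}V^m+\frac12\pr_l\vartheta$. By the second constraint,
$g^{ij}\pr_ik_{jl}-\pr_l\tr k$ is quadratic. So the divergences of $\nu h_\nu$ and $k_\nu$
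relative to $g_{\le\nu}$ lie in $\nu\bR_\nu$. For $g$ near $e$, a symmetric tensor $f$ is
determined by $\Pi(\xi)f$ and $g^{ij}\xi_if_{jl}$. Moreover $\Pi k=\frac12(u+\bar u)$ and
$p(g,D)\Pi h=i(\bar u-u)$. This proves \eqref{recon}.

We turn to the equation for $u$. The projection $\Pi$ annihilates symmetrized gradients.
It thus removes the linear terms $\pr^2N$, $\pr Y$ and $\pr V$ from \eqref{ADM}. It also
allows us to move the derivative in $h_{lj}\pr_iY^l$ and $Ng_{lj}\pr_iV^l$ to either
factor. Differentiating the definition of $u$, we find
\begin{equation}\label{ueq}
\begin{aligned}
\big(\pr_t+i\bp(\bh,D)\big)u\simeq N\Big\{&\Pi(\mathcal Q-2k\cdot k)
-\tfrac12[\Pi,g^{ab}]\pr_a\pr_bh-i(k\cdot\pr_gp)(g,D)\Pi h\\
&-\tfrac12\big(p(g,D)^2-p^2(g,D)\big)\Pi h+\tfrac i2\big(p(g,D)^*-p(g,D)\big)u\Big\}.
\end{aligned}
\end{equation}
Apart from coefficients $b(\bh)$, each term on the right is a multiplier of order zero
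applied to two sums of waves. The sign $\simeq$ means that we have omitted terms of the
same kind in which one factor is $\langle D\rangle(N-1,Y)$ or $\Phi$. The lemma now gives
\eqref{crude}, and Proposition \ref{background} is proved. \qed

\subsection{The null structure}
Fix $\la\ge\la_0$. We call a term \emph{negligible} if its part at frequency $\sim\la$ is
$O(\ve a_\la)$ in $X_\la^*$. Consider a multiplier of order zero applied to waves $f_\nu$
and $f'_{\la'}$, with $\nu\le\la'$. From now on $\mu=\min\{\nu,\la\}$. There are three
sources of negligible terms.
\begin{itemize}
\item Let $\la'\gtrsim\la$. Suppose that $f_\nu$ is a remainder, or that there is an extra
factor $O(\eta_{1/\mu})$. Then the term is $O(\nu\eta_{1/\mu}^2|f'_{\la'}|)$. By
\eqref{dual} its norm is $O(\ve^2\frac\nu\mu\mu^{-\de}a_{\la'})$.
\item Let $\la'\gtrsim\la$, and let $f'_{\la'}$ be a remainder. The term is
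$O(\nu\eta_{1/\mu}|f'_{\la'}|)$, and \eqref{Ra} gives the same bound for its norm.
\item Let $\la'\ll\la$. Then a coefficient $b$ has frequency $\gtrsim\la$. The sum of these
terms is bounded by $\la\eta_{1/\la}^2|\la P_{\gtrsim\la}b|$, which is negligible by Lemma
\ref{products}(a).
\end{itemize}
The bounds are summable in $\nu$ and $\la'$, since $\sigma>2$. They remain summable with an
extra factor $\la^{\ep}$ when $\nu>\La$.

In particular, the terms omitted in \eqref{ueq} are negligible. Up to negligible errors we
may also move all coefficients through the multipliers, evaluate them at $\bh_{\le\mu}$,
and substitute \eqref{recon} for both factors. We do this in \eqref{ueq}, and also in
$(\bp(\bh,D)-\bp(\bh_{\le\La},D))u$, which carries the extra factor $\la^{\ep}$. The result,
at frequencies $\sim\la$, is
\begin{equation}\label{quad}
\big(\pr_t+i\bp(\bh_{\le\La},D)\big)u
=\sum_{\pm_1,\pm_2}\ \sum_{\nu\le\la'}B_{m(\bh_{\le\mu})}(u_\nu^{\pm_1})u_{\la'}^{\pm_2}
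+\text{negligible}.
\end{equation}
The symbols $m=Nm'(g;\xi_1,\xi_2)$ are those computed with constant coefficients. They
have order zero, with a loss $\la^{\ep}$ if $\nu>\La$.

Let $\xi_3=\xi_1+\xi_2$. Let $\theta$ be the largest angle between the vectors
$\pm_1\xi_1$, $\pm_2\xi_2$ and $\xi_3$. The resonance function
\[
\Omega=N\big(p(\xi_3)\mp_1p(\xi_1)\mp_2p(\xi_2)\big)
\]
has modulus $\sim\mu\theta^2$ for small $\theta$, and $\gtrsim\mu$ otherwise.

\begin{lemma}
The symbols $m$ vanish to second order at $\theta=0$.
\end{lemma}

\begin{proof}
Let $f_1,f_2$ be the two input tensors. They satisfy $f_j(\xi_j,\cdot)=0$, with indices
raised by $g$, and $\Pi(\xi_3)$ annihilates $\xi_3$. Hence the contraction of any
$\xi_i/|\xi_i|$ with $f_1$, $f_2$ or $\Pi(\xi_3)$ is $O(\theta)$.

Consider the last four terms of \eqref{ueq}, and the difference of the two operators
$\bp$. In each of them, the input which comes from the coefficient is contracted twice with
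one of the frequencies. So they are $O(\theta^2)$.

The same holds for every term of $\mathcal Q$ in which the two derivatives are not
contracted with each other. The only other possible terms are
$g^{ab}\pr_a\vartheta\,\pr_bg_{ij}$ and $g^{ab}g^{cd}\pr_ag_{ic}\pr_bg_{jd}$. The first is
negligible by \eqref{ellrem}, and we discard it. The second has the coefficient $\frac12$,
as one checks on metrics $dx_1^2+\gamma(x_1)$. Together with $-2k\cdot k$ it forms the null
form
\[
\frac{g^{ab}\xi_{1a}\xi_{2b}}{p(\xi_1)p(\xi_2)}-(\pm_11)(\pm_21)=O(\theta^2).\qedhere
\]
\end{proof}

\subsection{The normal form; proof of the Reduction Theorem}
The terms of \eqref{quad} with $\nu\le\La$ and $\pm_2=+$ are of the form $M_\nu u$, where
$M_\nu$ is a null operator. This defines $\HH$. We remove the other terms by a change of
the unknown. Put
\[
\kappa=\la^{\ep}\quad\text{if }\nu>\La,\qquad
\kappa=\nu/\la\quad\text{if }\nu\le\La\text{ and }\pm_2=- .
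\]
In the second case $\theta\sim1$ and $|\Omega|\sim\la$.

Decompose each term into the regions $\theta\sim(\mu r)^{-1}$, $1/\mu\le r\le1$, and a last
region $\theta\les1/\mu$. We apply \eqref{tri}, with the factor of lowest frequency in the
role of $f$. When $\nu\gg\la$, that factor is the test function. The last region
contributes $O(\ve^4\mu^{-2}a_{\la'})$ in $L^\infty L^2$, which is negligible.

In the region of index $r$, divide the symbol by $i\Omega$ and evaluate its coefficients at
$g_{<1/r}$. The lapse cancels again. Call the resulting bilinear expression $\NN^r$. Its
symbol is $\kappa/\mu$ times an adapted one. By \eqref{tri} and \eqref{Wb},
\begin{equation}\label{nf}
|\langle\NN^r,w\rangle|\les c\sum_{x\in r\mathbb Z^n}\eta_r(x)\|u_{\la'}\|_{x,r}\|w\|_{x,r},
\qquad c=\frac\kappa{\mu r}\Big(\frac\mu\nu\Big)^{1/2}(\nu r)^{-\de}.
\end{equation}

Let $\NN$ be the sum of all the $\NN^r$. From \eqref{nf} we get, for $\rho\ge1/\la$,
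\begin{gather*}
\|\NN^r\|_{L^\infty L^2}\les c\,\ve^2r^{2\de}a_{\la'},\qquad
\|\NN^r\|_{L^2_{t,x}}\les c\,\ve r^{\frac12+\de}a_{\la'},\\
\|\NN^r\|_{x,\rho}\les c\,(\la r)^{3/4}\eta_\rho(x)\,\ve^4(\la')^{1-s}.
\end{gather*}
Summing these bounds shows that $\NN$ satisfies \eqref{Ra} and \eqref{Rb} at frequency
$\la$.

We compute $L\NN^r$ by using \eqref{crude} for both inputs. If all coefficients were
constant, we would get exactly the term to be removed. There are two kinds of errors.

The first kind arises when we replace the coefficients in the three equations by their
values at $\bh_{<1/r}$, move them through the multipliers, or differentiate them in time.
It also includes the action of the $M_\nu$, and the remainder in the equation for $u_\nu$.
By \eqref{osc} and \eqref{Rc}, each such error multiplies \eqref{nf} by $O(\la'\eta_r)$.
When $r<1/\La$ there is a further factor $\la^{\ep}$, due to the truncation in $\HH$. Apart
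from this factor, the norm of the error in $X_\la^*$ is at most a constant times
\[
c\,\la'\ve^2r^{1+2\de}a_{\la'}\le\ve^2\kappa\frac{\la'}\mu\nu^{-\de}r^\de a_{\la'} .
\]

The second kind comes from the remainder in the equation for $u_{\la'}$. By \eqref{nf} and
\eqref{Ra}, its norm is at most a constant times
\[
c\,(\la')^{1/2}\ve^2r^{\frac12+\de}a_{\la'}
=\ve^2\kappa\Big(\frac{\la'}\nu\Big)^{1/2}\nu^{-\de}(\mu r)^{-1/2}a_{\la'} .
\]

If $\nu\le\La$, then $\kappa\la'/\mu\sim1$. If $\nu>\La$, the losses are at most
$\la^{3\ep}\la'/\la$, and they are absorbed by $\nu^{-\de}$ and $a_{\la'}$. So all the
errors sum to $O(\ve^2a_\la)$.

Finally, let $u'$ be $u-\NN$, smoothly truncated in frequency outside
$\la/64\le|\xi|\le64\la$. The truncation changes $\psi_1(D)L(u-\NN)$ by
$O(\la^{-10}a_\la)$. The crude bound for $Lu'$ in $L^\infty L^2$ follows from
\eqref{crude} and \eqref{nf}. Thus $u'$ has all the properties stated in Theorem
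\ref{reduction}. This completes the proof of the Main Theorem. \qed

\end{document}
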